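\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}

\title[Non-uniquely ergodic directions]{Non-uniquely ergodic directions: the dichotomy in genus two and the Masur--Smillie constant}
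\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the Hausdorff dimension of the set of non-uniquely ergodic directions of every translation surface of genus two. It is $1/2$ if the surface is not a Veech surface and satisfies an explicit condition of P\'erez-Marco type, and it is $0$ otherwise. We also prove that the dimension is $1/2$ for almost every surface in every connected component of every stratum of genus at least two.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a translation surface of genus at least two, with area $|X|$ and set of zeros $\Sigma$. Let $\NUE(X)\subset\R\mathbb P^1$ be the set of directions whose straight-line flow is not uniquely ergodic. Let $\NE(X)\subset\NUE(X)$ be the set of those in which area is not ergodic. Masur \cite{Mas} proved that $\dim_H\NUE(X)\le1/2$. Wei and Yang \cite{WY} proved that equality holds for every non-Veech surface in an eigenform locus $\mathcal E_D\subset\cH(1,1)$ with $D$ not a square. We compute the dimension for every surface of genus two. The answer depends on how well $X$ is approximated by Teichm\"uller curves.

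On $V=H_1(X,\Sigma;\Z)$ consider the $\GL_2^+(\R)$-invariant form
\[
\xi_X(\gamma,\gamma')=\frac{\hol(\gamma)\times\hol(\gamma')}{|X|}.
\]

\begin{definition}
The \emph{height} $q(X)\in(0,\infty]$ is the least $q>0$ such that $q\,\xi_X(\gamma,\gamma')\in\Z$ for all $\gamma,\gamma'\in V$. In $\cH(2)$ we require this only of pairs with intersection number zero. Fix a norm on $V\otimes\R$ and put
\[
\Delta_X(Q)=\inf_{q(Y)\le Q}\|\xi_X-\xi_Y\|,\qquad
\cB(X)=\sum_{k\ge1}2^{-k}\log^+\log^+\frac1{\Delta_X(2^k)}.
\]
Here $Y$ runs over the surfaces of the same stratum, with all markings by $(X,\Sigma)$.
\end{definition}

In $\cH(2)$ the height is finite exactly on the eigenforms, which are the Veech surfaces of that stratum \cite{Cal,McM03}, and it equals $\sqrt D$ in discriminant $D$. In the other strata it is finite exactly on the orbits of square-tiled surfaces, where it counts the squares. Convergence of $\cB(X)$ does not depend on the norm.

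\begin{theorem}\label{thm:two}
For every translation surface $X$ of genus two,
\[
\dim_H\NE(X)=\dim_H\NUE(X)=
\begin{cases}
1/2&\text{if $X$ is not a Veech surface and $\cB(X)<\infty$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor}
A non-Veech surface $X$ of genus two has $\dim_H\NUE(X)=1/2$ if its periods are algebraic, or if $X\in\cH(1,1)$ and some value of $\xi_X$ is neither rational nor a Liouville number.
\end{corollary}

The second case contains the theorem of \cite{WY}, because on $\mathcal E_D$ the form $\xi_X$ takes a nonzero value in $D^{-1/2}\Z$. Our construction also applies in higher genus. Irrational slit tori are defined in Section~\ref{sec:split}.

\begin{theorem}\label{thm:all}
Let $\mathcal M$ be an affine invariant submanifold containing a surface with an irrational slit torus. Then $\dim_H\NE(X)=\dim_H\NUE(X)=1/2$ for almost every $X\in\mathcal M$. In particular, this holds for Masur--Veech almost every surface in every connected component of every stratum of genus at least two.
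\end{theorem}

Both lower bounds come from a tree of slit tori. A node is a slit torus together with a cylinder that fills all of it but a small area, its \emph{cost}. The costs have to be summable along each branch. In genus two we show that the cost can be halved unless the surface is extremely close to a Teichm\"uller curve whose height is at most a constant divided by the cost (Proposition~\ref{prop:key}). Near such a curve we advance with its parabolic elements. The number of these steps is the double logarithm in $\cB(X)$, and Section~\ref{sec:zero} shows that they cannot be avoided. In higher genus the new slits are supplied by Poincar\'e recurrence, and no effective equidistribution is needed.

\subsection{History}
The set $\NUE(X)$ has measure zero \cite{KMS}, and it is countable when $X$ is a Veech surface \cite{Vee}. Masur and Smillie \cite{MS} showed that on each component of a stratum its dimension is almost everywhere equal to a positive constant. The constant was shown to be $1/2$ for $\cH(2)$ by Athreya and Chaika \cite{AC}, and for hyperelliptic components by Chaika and Masur \cite{ChaM}. Recently Wei \cite{Wei2,Wei3} used effective equidistribution to treat $\cH(1,1)$ and one nonhyperelliptic component of $\cH(g-1,g-1)$ for each $g\ge3$. Theorem~\ref{thm:all} gives the constant in all cases.

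For individual surfaces, Cheung \cite{Che} found the first examples of dimension $1/2$. Cheung and Masur \cite{CM} found uncountably many nonergodic directions on each non-Veech surface of genus two. For double covers of a torus, Cheung, Hubert and Masur \cite{CHM} proved that the dimension is $1/2$ or $0$ according to the convergence of $\sum(\log\log q_{k+1})/q_k$ when the slit is horizontal. Wei \cite{Wei1} extended this to all slits; see also the work of Huang cited there. Chaika and Masur \cite[Question 1.8]{ChaM} asked whether any surface has dimension other than $0$ or $1/2$. Theorem~\ref{thm:two} answers this in genus two. We do not settle it in higher genus, although the dimension zero half of the theorem holds in every stratum (Theorem~\ref{thm:zero}).

Trees of slits go back to \cite{Che,CHM}. Comparing several twists along the same curves is an idea of \cite{CM,WY}. Random descent with positive probability of survival is used in \cite{Wei2,Wei3}, and \cite{Wei3} uses horocycle returns of slits to construct slowly divergent rays.

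\section{Splittings and Dehn twists}\label{sec:split}

We write $|A|$ for the area of a set and $\sys Y$ for the length of a shortest saddle connection. The constants $C,c>0$ may change from line to line. Unless stated otherwise, they depend only on the stratum and on the number $\beta$ below, as does the meaning of ``$N$ large''.

\begin{definition}
A \emph{slit torus} $(T,z)$ in $X$ is an open subsurface with $|T|<|X|$, bounded by two saddle connections of holonomy $z$, and isomorphic to a torus $\R^2/L$ cut along an embedded segment of holonomy $z$. It is \emph{irrational} if no nonzero vector of $L$ is parallel to $z$. It is \emph{$\beta$-balanced} if $\beta\le|T|/|X|\le1-\beta$. A \emph{flag} is a triple $F=(T,a,z)$ with $a\in L$ primitive and $0<a\times z<|T|$. Its \emph{cost} is $\epsilon(F)=a\times z$.
\end{definition}

Thus $T$ is the union of a cylinder $E(F)$ with core $a$ and a parallelogram spanned by $a,z$. Let $X_F$ be the image of $X$ under the linear map sending $(a,z)$ to $(e_1,e_2)$. Lengths, areas and costs are computed on whichever linear image of $X$ is named. We compare slit tori up to complement, by
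\[
d(T,T')=\min\big(|T\triangle T'|,\ |X|-|T\triangle T'|\big).
\]

Suppose that $F'=(T',a,z')\ne F$ has the same cylinder as $F$, and that $z'=(x,y)$ on $X_F$. Then
\begin{equation}\label{eq:forward}
d(T,T')\le\epsilon(F)+\epsilon(F'),\qquad |x|\ge\max(1,y).
\end{equation}
For the second inequality, the two parallelograms stand on the same boundary of the cylinder. If the inequality failed, a vertex of one would lie in the other without being one of its vertices.

Let $z^\circ\perp z$ satisfy $z^\circ\times z=1$. A vector with $a\times z=x>0$ can be written $a=x(z^\circ+sz)$, and we call $s$ its \emph{slope}. Distinct flags of the same slit torus satisfy
\begin{equation}\label{eq:slopes}
|s-s'|=\frac{|a\times a'|}{xx'}\ge\frac{|T|}{xx'}.
\end{equation}

In genus two the complement of $T$ is well understood \cite{McM07,CM}. In $\cH(1,1)$ it is a slit torus $(T^c,z)$, whose lattice we call $M$. In $\cH(2)$ it is a cylinder with core $z$, and the complement $T^*$ of $E(F)$ is a slit torus with slit $a$. This gives the \emph{dual flag} $F^*=(T^*,z,-a)$, which has the same cost as $F$, and $d(T,T^*)\le\epsilon(F)$.

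\subsection{Dehn twists}
The following is the twist of \cite[Lemma 3.1]{CM}.

\begin{lemma}\label{lem:twist}
Let $F$ be a flag in $\cH(1,1)$, and let $b\in M$ be primitive with $0<b\times z\le|T^c|$. Let $(a,u)$ and $(b,v)$ be positive bases of $L$ and $M$. If $k\in\Z$ and $z_k=z+k(a+b)$ satisfies $a\times z_k>0$ and $b\times z_k>0$, then there is a flag $(T_k,a,z_k)$ with cylinder $E(F)$. Its lattices are $L_k=\langle a,u+kb\rangle$ and $M_k=\langle b,v+ka\rangle$. The group $L_k\times z_k$ is generated by
\begin{equation}\label{eq:group}
a\times z+k\,(a\times b)\quad\text{and}\quad u\times z+k\,(u-z)\times(a+b).
\end{equation}
\end{lemma}

\begin{proof}
The parallelograms spanned by $a,z$ and by $b,z$ form an annulus with embedded interior. Its universal cover is the strip between the broken line $0,a,a+b,2a+b,\dots$ and the translate of this line by $z$, which is also its translate by $z_k$. By hypothesis the line is monotone transversally to $z_k$. So the strip is tiled by parallelograms spanned by $a,z_k$ and by $b,z_k$. The first of these forms $T_k$ together with $E(F)$. Since $u-z$ crosses $E(F)$, we get $L_k=\langle a,u-z+z_k\rangle$, and likewise for $M_k$.
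\end{proof}

\subsection{Dissections}
In genus two, a \emph{dissection} of $F$ is a decomposition of the surface into parallelograms with vertices at the zeros, of the following kind. It consists of the parallelogram and the cylinder of $F$, together with the cylinder of $F^*$ in $\cH(2)$, or the parallelogram and cylinder of a flag $(T^c,b,z)$ in $\cH(1,1)$. Each cylinder is cut along a crossing saddle connection. The classes of the edges form a basis of $V$.

We call $F$ \emph{$H$-tame} on $Y$ if it has a dissection whose edges have length at most $H$ and whose parallelograms have area at least $1/H$. We use three elementary facts, with $H\ge2$.
\begin{enumerate}
\item[(D1)] If $F$ is $H$-tame on $Y$, then $\sys Y\ge H^{-C}$. A saddle connection of length $l$ has coordinates at most $H^C(1+l)$ in the basis of edges.
\item[(D2)] A dissection persists along any path of periods on which the signed areas of its parallelograms stay positive.
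\item[(D3)] If $|Y|,1/\sys Y,|a|,|z|\le H$, then $F$ has a dissection with edges at most $H^C$.
\end{enumerate}
For (D3) in $\cH(1,1)$, Minkowski's theorem gives a primitive $b\in M$ with $|b\times z|<|T^c|$ and $|\langle b,z\rangle|\le|z|^2$. It is not parallel to $z$, because the slit is embedded.

\subsection{New flags from old}
We first keep the cylinder and change the slit.

\begin{lemma}\label{lem:forward}
Let $F$ be a $\beta$-balanced flag in genus two. Suppose that $Y=X_F$ has large area $N$, and put $\sigma=\min(1,\sys Y)$. There is a flag $(T_1,a,z_1)\ne F$ with cylinder $E(F)$ which, on $Y$, has $|z_1|\le2N$, has cost at most $4$, and is $(N/\sigma)^C$-tame.
\end{lemma}

\begin{proof}
In $\cH(2)$, take $z_1=(|T^*|,y)$ in the lattice of $T^*$ with $1\le y<2$, and pass to the dual of $(T^*,z_1,-a)$.

In $\cH(1,1)$, put $B=|T^c|$ and $\delta=\sigma/(100N)$. We claim that some primitive $b=(x,y)\in M$ has $0<x\le B-\delta$ and satisfies
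\[
|y|\le1-\delta,\qquad\text{or}\qquad |y|\le3\ \text{ and }\ x\ge4.
\]
Minkowski's theorem gives a primitive $b$ with $0<x\le B$ and $|y|<1$. It can fail in two ways.

Suppose that $x>B-\delta$. Take $m=(B/x)z+tb\in M$ with $0\le t<1$. The vectors $m-z$ and $m-b-z$ join zeros in the closure of the (possibly degenerate) cylinder with core $b$, so they have length at least $\sigma$. Hence $tx\ge\sigma/4$ and $(1-t)x\ge\sigma/4$, and one of $m$, $b-m$ will do.

Suppose instead that $|y|>1-\delta$ and $x<4$. The diagonals $b\pm z$ are saddle connections, so $x\ge\sigma/2$. There is a vector $(x',y')$ completing $b$ to a basis of $M$ with $1\le|y'|<2$ and $|y|x'=B-x|y'|$. Then $4\le x'\le B-\delta$, and the claim follows.

Now twist along $(a,b)$ with $k=\pm1$, taking $ky\le0$ in the first alternative and $ky\ge0$ in the second. Then $a\times z_k=1+ky\in[\delta,4]$ and $b\times z_k=x-ky\ge\sigma$. The two cylinders have areas $|T|-1$ and $B-x\ge\delta$.
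\end{proof}

To keep the slit and change the cylinder we use nondivergence. Let $u_s(x,y)=(x,y-sx)$.

\begin{theorem}[{\cite[Theorem 6.3]{MW}}]\label{thm:MW}
For each stratum, including that of once-marked tori, there are $C,\alpha,\rho_0>0$ with the following property. Let $|Y|=1$, let $I$ be an interval, and let $0<\varepsilon<\rho\le\rho_0$. Suppose that every saddle connection has length at least $\rho$ on $u_sY$ for some $s\in I$. Then $\{s\in I:\sys(u_sY)<\varepsilon\}$ has measure at most $C(\varepsilon/\rho)^\alpha|I|$.
\end{theorem}

\begin{lemma}\label{lem:exits}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $Y$, of any genus, have large area $N$. Let $(T,w,z)$ be a $\beta$-balanced flag of cost at most $1$, and let $K\ge N$ be an upper bound for $|w|$, $|z|$, $1/|z|$ and $1/(w\times z)$. If $R\ge K^6$, then at least $cR/N$ flags $F=(T,a,z)$ have cost in $[c_0,1/c_0]$ and slope in $[R,2R]$. If $\sys Y\ge1/K$, we may also require that
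\[
\sys Y_F\ge N^{-C}\min(1,\sys Y/|z|).
\]
\end{lemma}

\begin{proof}
Let $Y_s$ and $L_s$ denote $Y$ and $L$ in the basis $(z^\circ+sz,z)$, so that $Y_s=u_sY_0$. Put $I=[-2R,2R]$. The slope of $w$ is at most $K^3$ in absolute value. When $s$ equals this slope, every vector of $L_s$ independent of $w$ has $|y|\ge|T|$. At $s=2R$ the same holds for $w$ itself.

Divide the coordinate $y$ by $|T|$ and apply Theorem~\ref{thm:MW} to the resulting unimodular lattices. For at least half of all $s\in[R,2R]$ they lie in a fixed compact set. For such $s$ there is a primitive $a$ with $a\times z\in[c_0,1/c_0]$ and slope within $C|T|$ of $s$. This gives $cR/N$ flags.

Next, a saddle connection $(x,y)$ of $Y_0$ with $|y|\le\sys Y/(2|z|)$ has $|x|\ge K^{-2}/2$, so it has length at least $1$ on $Y_{2R}$. Hence every saddle connection reaches the length $\rho=\frac12\min(1,\sys Y/|z|)$ on $I$. By Theorem~\ref{thm:MW}, the set where $\sys Y_s<\rho N^{-C}$ has measure at most $R/N^2$. The slopes of our flags are $1$-separated by \eqref{eq:slopes}, and $\sys Y_s$ changes by a bounded factor on a unit interval. So only $O(R/N^2)$ flags need be discarded.
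\end{proof}

\section{Rigid splittings}

In this section the genus is two. We identify the obstruction to lowering the cost.

\begin{definition}
A flag $F$ is \emph{rigid} if the following holds on $X_F$. In $\cH(1,1)$, all cross products of relative periods lie in $\frac14\Z$. In $\cH(2)$, with $h_1=|E(F)|$ and $h_2=|E(F^*)|$, the lattices of $T$ and $T^*$ are $\langle e_1,(h_1+1)e_2\rangle$ and $\langle(h_2+1)e_1,e_2\rangle$, and both $h_1(h_2+1)$ and $h_2(h_1+1)$ are integers.
\end{definition}

\begin{lemma}\label{lem:rigid}
Let $F$ be rigid and $\beta$-balanced, and let $Y_0=X_F$ have large area $N$.
\begin{enumerate}
\item[(a)] We have $q(Y_0)\le4N$.
\item[(b)] The flag $F$ has an $N^C$-tame dissection on $Y_0$. The values of $\xi_{Y_0}$ on its edges are algebraic numbers of degree at most $2$ and height at most $N^C$.
\item[(c)] There are affine multitwists $\phi,\psi$ of $Y_0$ with derivatives $\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\p'&1\end{smallmatrix}\right)$, where $1\le p,p'\le N^C$.
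\end{enumerate}
\end{lemma}

\begin{proof}
In $\cH(1,1)$ the surface is tiled by $16N$ squares of side $1/4$, and (a), (b) follow using (D3). For $p$ take the product of the circumferences, counted in squares, of the at most three horizontal cylinders. Define $p'$ similarly.

In $\cH(2)$ the surface is L-shaped, and we take $p=h_2+1$ and $p'=h_1+1$. Since $h_1-h_2\in\Z$, the $h_i$ are algebraic integers of degree at most $2$, which gives (b). The pairs $(a,u)$ and $(v,z)$ with $u=(h_1+1)e_2$ and $v=h_2e_1$ form a symplectic basis. The kernel of the intersection form on $\Lambda^2V$ is spanned by $a\wedge z$, $a\wedge v$, $u\wedge z$, $u\wedge v$ and $a\wedge u-v\wedge z$. The cross product is integral on these, which gives (a).
\end{proof}

\begin{proposition}\label{prop:exact}
Let $F$ be $\beta$-balanced, and let $Y=X_F$ have large area $N$. Then either $F$ is rigid, or $Y$ has a flag $(T',a',z')$ of cost at most $1/2$ with $|a'|,|z'|\le N^C$ and $d(T,T')\le N^{9/10}$.
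\end{proposition}

\begin{proof}
Suppose that there is no such flag, for an exponent large enough to cover the finitely many polynomial bounds met below. Each slit torus $(T',z')$ that we consider will have $d(T,T')\le N^{9/10}$ and $|z'|\le N^C$. Its lattice $L'$ will contain a primitive $w$, not parallel to $z'$, with $|w|\le N^C$. For each of them,
\begin{equation}\label{eq:cyclic}
L'\times z'\ \text{ is a cyclic group whose generator exceeds }1/2.
\end{equation}
Indeed, we may assume that $r=w\times z'>0$, and then $r>1/2$. Complete $w$ to a basis $(w,w')$ with $w'\times z'=\theta r$ and $0\le\theta<1$, so that $|w'|\le N^C$. By Dirichlet's theorem there are coprime $m,n$ with $1\le n<2r$ and $|(nw'-mw)\times z'|\le1/2$. This cross product must vanish, so the group is generated by $r/n$.

\medskip\noindent\textbf{The stratum $\cH(2)$.}
By \eqref{eq:cyclic} the lattices of $T$ and $T^*$ have the required form. The vector $a'=(1,h_1+1)$ defines a flag of $T$ of cost $1$. Its dual has slit $\pm a'$ and lattice $\langle z,(h_2,0)+a'\rangle$. So \eqref{eq:cyclic} gives $h_2(h_1+1)\in\Z$. By symmetry $h_1(h_2+1)\in\Z$.

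\medskip\noindent\textbf{The stratum $\cH(1,1)$.}
Put $A=|T|$, $B=|T^c|$ and $x(w)=w\times z$. By \eqref{eq:cyclic}, $L=\langle a,u\rangle$ with $u=(0,A)$. The vectors $a_n=a+nu$ define flags of cost $1$.

\smallskip\noindent\emph{Step 1: for $0\le n\le N^C$, some $b_n=\lambda_na_n$ with $1/2<\lambda_n\le B$ is primitive in $M$.}
Minkowski's theorem gives a primitive $b\in M$ with $0\le x(b)\le B$ and $\rho:=|a_n\times b|<1$. Since the slit is embedded, $x(b)>0$, and then $x(b)>1/2$ by \eqref{eq:cyclic}. We must show that $\rho=0$.

Suppose not. Twisting along $(a_n,b)$ in the appropriate sense gives flags of cost $1-k\rho$ for all $1\le k<1/\rho$. Put $\tau=(A-1)(1+x(b))\le N^2$. If $\rho<1/4$, then \eqref{eq:group} and \eqref{eq:cyclic} show that $\tau/(1-\rho)$ and $2\tau/(1-2\rho)$ are integers. Subtracting twice the first from the second gives $6\tau\rho\ge1$. So in every case $1/\rho\le6N^2$. The largest admissible $k$ now gives cost at most $1/2$, a contradiction.

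\smallskip\noindent\emph{Step 2: the tori are isogenous.}
The cross products of $b_0,b_1,b_2$ lie in $B\Z$, so $\lambda_0/\lambda_1=(b_0\times b_2)/(2\,b_1\times b_2)$ is rational of height at most $N^C$. Hence $M=\nu M_0$, where $\nu>0$, $M_0\subset L$, and $L/M_0$ is cyclic of some order $\ell$. The cross products between $L$ and $M$ generate $G\Z$, where $G=\nu A$ and $G^2\ell=AB$. This group is also generated by $B/\lambda_0$ and $B/\lambda_1$. Therefore $G\ge N^{-C}$ and $\ell\le N^C$.

By the Chinese remainder theorem, some $a_n$ with $0\le n<\ell$ generates $L/M_0$. Replace $a$ by $a_n$; this does not affect rigidity. With $\mu=\nu\ell$ we now have
\[
M=\langle\mu a,\,v\rangle,\qquad v=\nu(u+ja),\qquad 0\le j<\ell,\qquad G=B/\mu\ge1,
\]
the last inequality by Step 1.

\smallskip\noindent\emph{Step 3: parallel twists.}
Twisting once along $(a,\mu a)$ and applying \eqref{eq:group} and \eqref{eq:cyclic} gives
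\begin{equation}\label{eq:mu}
(1+\mu)(A-1)\in\Z.
\end{equation}
Let $1\le m\le\min(G,\sqrt N)$ and $a'=ma\pm u$. The primitive vector of $M$ along $a'$ is $\lambda a'$, where $\lambda=\mu/\gcd(m\mp j,\ell)$, and $x(\lambda a')\le B$. We claim that
\begin{equation}\label{eq:lambda}
(1+\lambda)(A-m)\in\Z.
\end{equation}
Call this number $\tau$. After $k$ twists along $(a',\lambda a')$, the group \eqref{eq:group} is $\langle m,\mp1-k\tau\rangle$. So $\tau$ is rational, say with denominator $Q$. If $k$ is the largest divisor of $m$ coprime to $Q$, the group is $Q^{-1}\Z$. Thus $Q=1$.

\smallskip\noindent\emph{Step 4: the case $G\le N^{3/4}$.}
Choose $b\in\pm v+\Z\mu a$ with $x(b)\in(B-\mu,B]$ if $\mu\le B/2$, and with $x(b)\in[\mu/2,\mu]$ otherwise. Then $x(b)\ge B/4$ and $|a\times b|=G$. For $1\le k\le N^{1/10}$ we may twist $k$ times along $(a,b)$ in the sense that raises the cost. The group \eqref{eq:group} becomes
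\[
\langle1+kG,\ k\tau\rangle,\qquad \tau=(A-1)(1+x(b)).
\]
By \eqref{eq:cyclic} for $k=1,2$, the numbers $G$ and $\tau$ are rational of height at most $N^C$. Write $G=P/Q$ and $\tau=S/Q$ with $\gcd(P,Q,S)=1$.

A prime dividing both $Q+kP$ and $kS$ divides $n=QS$, and each such prime does so for at most one residue class of $k$. By inclusion--exclusion, at least $N^{1/10}\varphi(n)/n-2^{\omega(n)}$ of our values of $k$ avoid all these classes. This is positive for large $N$, because $n\le N^C$. For such a $k$ the group is $Q^{-1}\Z$. Hence $G$ and $\tau$ are integers.

Now $A\,x(w)=w\times u\in G\Z$ for every $w\in M$. So $A\mu\in\Z$, and $\tau\in\Z$ and \eqref{eq:mu} give $A-x(b)\in\Z$ and $A-\mu\in\Z$. The integer $x(b)-\mu$ is not zero. Otherwise $\mu>B/2$, so $G=1$ and $\pm z=b-\mu a\in M$, whereas the slit is embedded. Since $M\times z$ is cyclic, $\mu$ is rational. It is a root of $t^2+(A-\mu)t-A\mu$, so it is an integer. Thus $L,M\subset\Z^2$ and $F$ is rigid.

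\smallskip\noindent\emph{Step 5: the case $G>N^{3/4}$.}
Here $\ell\le\sqrt N/4$, so \eqref{eq:lambda} holds for $1\le m\le2\ell$. In particular $(1+\nu)(A-m)\in\Z$ whenever $m\equiv\pm j\pmod\ell$ in this range. Comparing these relations gives
\[
\mu\in\Z,\qquad \nu j\in\tfrac12\Z,\qquad(1+\nu)A\in\tfrac12\Z.
\]
If $1/\nu\in\Z$, then $\mu$ divides $\ell$, and $m\equiv j+\mu$ gives $\lambda=1$ in \eqref{eq:lambda}. So $A$ and $\nu A$ lie in $\frac12\Z$. Thus $L,M\subset\frac12\Z^2$ and $F$ is rigid.

In general, twist once along $(a,\mu a)$. The new flag has cost $1$ and lattices $L$ and $\langle\mu a,v+a\rangle$. Since $(u+ja)\times(v+a)=-A$, its invariants satisfy $1/\nu'=A/G'\in\Z$. The argument so far, applied to this flag, shows that all cross products lie in $\frac14\Z$.
\end{proof}

We need a stable version of this dichotomy. It comes from rounding the periods.

\begin{lemma}\label{lem:round}
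For each $n$ there is $C$ with the following property. Let $y\in\R^n$, $|y|\le H$ and $2\le H\le K$. There are $K'\in[K,K^C]$ and $y_0\in\R^n$ with $|y-y_0|\le K'^{-2}$ such that every integer polynomial $P$ of degree at most $2$ and height at most $H$ has $P(y_0)=0$ or $|P(y_0)|\ge1/K'$.
\end{lemma}

\begin{proof}
Let $r$ be the dimension of the space of polynomials of degree at most $2$. For an $r$-tuple $\mathbf P$ of these and $h>0$, let $f(\mathbf P,h)$ be the minimum of $\max_i|P_i|$ over the points of norm at most $h$ at distance at least $1/h$ from the common real zero set. Put $f=1$ if there are no such points. Then $f$ is positive, and it is semialgebraic over $\Q$ by the Tarski--Seidenberg theorem. If $h\ge2$ is an integer and $\mathbf P$ has integer coefficients at most $h$, then $f(\mathbf P,h)$ is therefore a root of a nonzero integer polynomial of bounded degree and height at most $h^C$. So $f(\mathbf P,h)>h^{-C_1}$.

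Put $K_i=\lceil K\rceil^{C_2^{i+1}}$ with $C_2$ large. Let $S_i$ be the span of the integer polynomials of degree at most $2$ and height at most $H$ with $|P(y)|\le2/K_i$. Then $S_i=S_{i+1}$ for some $i\le r$. The bound on $f$, with $h=K_i^2$, gives a common zero $y_0$ of $S_{i+1}$ within $K_i^{-2}$ of $y$. Every other $P$ has $|P(y)|>2/K_i$, and so $|P(y_0)|\ge1/K_i$. Take $K'=K_i$.
\end{proof}

\begin{definition}
A \emph{model} for a flag $F$ of $X$ consists of a dissection of $F$ and a rigid flag, on a normalized surface $Y_0$ of the same stratum, with a dissection as in Lemma~\ref{lem:rigid}(b). Matching the dissections makes $\xi_{Y_0}$ a form on $V$. The \emph{defect} of the model is the maximum $\delta$ of $|\xi_X-\xi_{Y_0}|$ over pairs of edges.
\end{definition}

The holonomy of an edge $e$ on $X_F$ is $(\xi_X(e,z),\xi_X(a,e))/\xi_X(a,z)$. So if $N=|Y_0|$ and $\delta\le N^{-C}$, then the edges of $X_F$ and $Y_0$ differ by at most $N^C\delta$.

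\begin{proposition}\label{prop:key}
Fix $\kappa\in(0,1)$, and allow constants to depend on it. Let $F$ be $\beta$-balanced and $H$-tame on $Y=X_F$, where $N=|Y|\le H$ is large. Let $K\ge H^C$. Then $Y$ has a flag $F'=(T',a',z')$ with $|a'|,|z'|\le N^C$ and $d(T,T')\le N^{19/20}$ such that either
\begin{enumerate}
\item[(a)] $K^{-C}\le\epsilon(F')\le2\kappa$, or
\item[(b)] $\kappa/2\le\epsilon(F')\le2$, and $F'$ has a model of defect at most $1/K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ list the coordinates of the edges other than $a,z$. Apply Lemma~\ref{lem:round} with a suitable power of $H$ in place of $H$. By (D2), $y_0$ defines a surface $Y_0$ on which $F$ persists. Apply Proposition~\ref{prop:exact} to $Y_0$ repeatedly, at most $1+\log_2(1/\kappa)$ times. We obtain a flag $F'$ with $|a'|,|z'|\le N^C$ and $d(T,T')\le CN^{9/10}$. It either has cost at most $\kappa$, or is rigid with cost in $(\kappa,1]$.

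Take a dissection of $F'$ with edges at most $H^C$, using Lemma~\ref{lem:rigid}(b) in the rigid case and (D3) otherwise. By (D1), the areas of its parallelograms are values at $y_0$ of integer quadratic polynomials of height at most $H^C$. So they are at least $1/K'$. Moving from $y_0$ to $y$ changes all the lengths and areas involved by at most $H^CK'^{-2}$. By (D2), $F'$ persists on $Y$ and has the stated properties.
\end{proof}

\begin{lemma}\label{lem:wait}
Let $F$ have a model $Y_0$ of area $N$ and defect $\delta\le R^{-10}$, where $R\ge N^C$. For $i\in\{0,1\}$ and integers $n\in[R,2R]$, the image of $F$ under $\phi^i\psi^n$ is realized on $X$ by a flag $F_{i,n}=(T_i,a_{i,n},z_i)$ with the following properties.
\begin{enumerate}
\item[(a)] It has the model $Y_0$, giving the same form on $V$, with defect at most $R^3\delta$. For at least $R/3$ values of $n$ the defect is at least $N^{-C}\delta$.
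\item[(b)] We have $T_0=T$, and $(T_1,a,z_1)$ is a flag with cylinder $E(F)$.
\item[(c)] On $X_F$, $z_i=(ip,1)+O(R^{-5})$ and $a_{i,n}=e_1+np'z_i+O(R^{-5})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $f=\phi^i\psi^n$ preserves areas and $\xi_{Y_0}$. It acts on the basis of edges by a matrix with entries at most $N^CR$. So the image of the dissection persists from $Y_0$ to $X_F$ by (D2), and the new defect is the maximum of $|(\xi_X-\xi_{Y_0})(fe,fe')|$. This gives the upper bound in (a), and also (c). Part (b) holds because $\psi$ preserves $T$ and $\phi$ preserves $E(F)$.

Each expression $(\xi_X-\xi_{Y_0})(fe,fe')$ is a polynomial in $n$ of degree at most $2$. One of them has absolute value at least $N^{-C}\delta$ at $n=0$. By Lagrange interpolation it cannot be much smaller than this at three $R/5$-separated points of $[R,2R]$. This gives the lower bound.
\end{proof}

\section{Tree structure of splittings}

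From now on $|X|=1$. To a flag we attach the interval of directions
\[
J(F)=\{[a+sz]:|s|\le2\}.
\]

\begin{definition}\label{def:tree}
Let $0<\zeta<1/10$. A \emph{$\zeta$-tree} is a rooted tree of flags of $X$ satisfying the following conditions. Here $F'$ is any child of a node $F$, and $n(F)$ is the number of children.
\begin{enumerate}
\item[(i)] Every node has $|a|\ge4|z|$ and $\epsilon(F)\ge|a|^{-\zeta}$.
\item[(ii)] The intervals of the children of $F$ are disjoint and lie in $J(F)$.
\item[(iii)] $2|a|\le|a'|\le|a|^{1+\zeta}$ and $n(F)\ge(|a'|/|a|)^{1-\zeta}$.
\item[(iv)] Along each infinite branch, $\sum_jd(T_j,T_{j+1})<\min(|T_0|,1-|T_0|)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:children}
Let $F$ have $|a|\ge4|z|$. Let $(T',z')$ be a $\beta$-balanced slit torus, and consider a family of flags $F'=(T',a',z')$ of cost less than $\beta/4$. Let $\Lambda\ge C$ and $R\ge\Lambda^6$. Suppose that, on $X_F$, the slit $z'$ is parallel to $(1,s)$ with $|s|\le3/2$, that $|z'|$ and the costs lie in $[1/\Lambda,\Lambda]$, and that the slopes lie in $[R/\Lambda,R\Lambda]$. Then the family satisfies \textup{(ii)}, and on $X$ we have $|a'|\ge4|z'|$ and $R\Lambda^{-4}\le|a'|/|a|\le R\Lambda^4$.
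\end{lemma}

\begin{proof}
If $F'$ has cost $x$, then $J(F')$ consists of the slopes within $2/x$ of that of $a'$. So disjointness follows from \eqref{eq:slopes}. On $X_F$ the interval $J(F')$ lies within angle $O(\Lambda^3/R)$ of $z'$, hence in $J(F)$. Returning to $X$ multiplies lengths in the directions of $J(F)$ by a factor comparable to $|a|$.
\end{proof}

\begin{theorem}\label{thm:tree}
Let $X$ have genus two and $\cB(X)<\infty$. Fix $\beta$ and $\zeta$. For every large $k_0$ and every $\sigma_0\in(0,1)$ there is $t_0$ with the following property. Every $2\beta$-balanced flag $F$ with $2^{k_0}\epsilon(F)\in[c_0,1/c_0]$, $\sys X_F\ge\sigma_0$ and $|a|\ge\max(e^{t_0},4|z|)$ is the root of a $\zeta$-tree without leaves.
\end{theorem}

The proof occupies the rest of the section. We choose a small $\eta>0$, then $k_0$, then $t_0$. For a node $F$ write
\begin{gather*}
t=\log|a|,\qquad N=1/\epsilon(F),\qquad\sigma=\min(1,\sys X_F),\\
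R_0=e^{\eta^3t},\qquad R_1=e^{\eta^2t},\qquad R_2=e^{\eta t},\qquad K=R_1^{30}.
\end{gather*}

Every node will be $\beta$-balanced, will have a \emph{level} $k$, and will be of one of two kinds. A \emph{free} node has $2^k\epsilon(F)\in[c_0,1/c_0]$. A \emph{modelled} node has $c\le2^k\epsilon(F)\le10c_0^{-2}$ and comes with a model of defect at most $R_1^{-5}$. The root is free of level $k_0$.

Each step will raise $k$ by at most $1$, multiply $t$ by at least $1+\eta^2/2$, and divide $\sigma$ by at most $N^C$. At depth $j$ we therefore have $\log(N/\sigma)=O((j+1)^2)$, while $t\ge(1+\eta^2/2)^jt_0$. Hence
\begin{equation}\label{eq:small}
(N/\sigma)^{j+1}=R_0^{o(1)}\quad\text{as }t_0\to\infty,\text{ uniformly over the tree.}
\end{equation}

\subsection{Inductive step}
If $F$ is modelled with defect $\delta\le R_1^{-10}$, we say that $F$ \emph{waits}. Apply Lemma~\ref{lem:wait} with $R=R_1$. The children are the flags $F_{1,n}$ of defect at least $N^{-C}\delta$. They are modelled of level $k$, with defect at most $R_1^{-7}$.

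If $F$ does not wait, we first choose an auxiliary flag $P=(T_1,a_1,z_1)$.
\begin{itemize}
\item If $F$ is free, take $(T_1,z_1)$ from Lemma~\ref{lem:forward}. Then take $a_1$ from Lemma~\ref{lem:exits} with $R=R_0$, applied to $X_F$ scaled by $1/2$.
\item If $F$ is modelled, take $P=F_{1,n}$ from Lemma~\ref{lem:wait} with $R=R_0$, choosing $n$ so that $P$ has defect in $[R_1^{-11},R_1^{-4}]$.
\end{itemize}
In both cases $c\le2^k\epsilon(P)\le10c_0^{-2}$ and $\sys X_P\ge\sigma N^{-C}$. Also $P$ is $R_0^C$-tame on $X_P$. In the first case this is seen by keeping the dissection of Lemma~\ref{lem:forward} outside $T_1$. Apply Proposition~\ref{prop:key} to $P$, with $\kappa=c_0^2/40$ and the above $K$, to get a flag $F'=(T',a',z')$.

\smallskip\noindent\emph{Alternative \textup{(a)}.}
Then $F'$ has cost at most $2^{-k-1}$ on $X$. Scale $X_P$ to area $2^{k+1}$ and apply Lemma~\ref{lem:exits} to $F'$ with $R=R_2$. This is allowed because $R_2\ge K^C$ for small $\eta$. The resulting flags are the children of $F$. They are free of level $k+1$, and their normalized surfaces have systole at least $\sigma N^{-C}$.

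\smallskip\noindent\emph{Alternative \textup{(b)}.}
This occurs only if $F$ is free. Otherwise let $\xi_0,\xi_0'$ be the forms of the models of $P$ and $F'$. By (D1), the two bases of edges differ by a unimodular matrix with entries at most $N^C$. In the basis of $P$ we get $\|\xi_X-\xi_0'\|\le N^C/K$, while $\|\xi_X-\xi_0\|\in[R_1^{-11},R_1^{-4}]$. Thus $0<\|\xi_0-\xi_0'\|\le2R_1^{-4}$. But by Lemma~\ref{lem:rigid}(b) and Liouville's inequality, distinct such forms differ by at least $N^{-C}$. This contradicts \eqref{eq:small}.

For free $F$, the children are the flags $F'_{0,n}$ of Lemma~\ref{lem:wait} with $R=R_1$. They are modelled of level $k$, with defect at most $R_1^{-27}$. The area of the model is unchanged by later waiting steps, so the costs stay in the required range.

\smallskip\noindent\emph{Position of the children.}
We check the hypotheses of Lemma~\ref{lem:children}, working on $X_F$. By \eqref{eq:forward}, $|z_1|\ge1$ and $z_1$ is parallel to $(1,s)$ with $|s|\le1$. This suffices if $F$ waits. Otherwise $z'=\lambda a_1+\lambda'z_1$ with $|\lambda|,|\lambda'|\le N^C$, and $a_1=x(z_1^\circ+s_1z_1)$ with $s_1\ge cR_0$. Hence
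\[
z'=\lambda x\,z_1^\circ+(\lambda xs_1+\lambda')z_1,\qquad |\lambda x|\le\frac{|z'|+N^C}{s_1}.
\]
Since $|z'|\ge\sigma$, the angle between $z'$ and $z_1$ is at most $N^C/(\sigma R_0)$. This is $o(1)$ by \eqref{eq:small}. Also $|z'|\le R_0^2$.

Passing between the normalizations used above changes slopes by a bounded factor and an additive term at most $R_0^C$. So Lemma~\ref{lem:children} applies with $\Lambda=R_0^C$ and with $R$ equal to $R_1$ or $R_2$. In each case there are at least $R/R_0$ children, and $\log\Lambda\le C\eta\log R$. For small $\eta$ this gives (i)--(iii) and the stated growth of $t$. A modelled child has $\log|a'|\le(1+2\eta^2)t$, so its defect satisfies the bound required at that child. Its normalized surface has systole at least $N^{-C}$ by (D1).

\subsection{The area exchanged}
Follow a branch. At level $k$ at most two of its nodes do not wait, and each of these moves the slit torus by at most $C2^{-k/20}$. A node that waits moves it by at most $C2^{-k}$, by \eqref{eq:forward}. It remains to count the nodes that wait.

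Let the first modelled node of level $k$ have parameter $t_*$ and defect $\delta_*$. The edges of its dissection have length at most $e^{2t_*}$ on $X$. So the unimodular matrix relating them to a fixed basis of $V$, and its inverse, have entries at most $e^{Ct_*}$. By Lemma~\ref{lem:rigid}(a),
\[
\Delta_X(C2^k)\le e^{Ct_*}\delta_*.
\]
After $i$ waiting steps the defect is at least $N^{-Ci}\delta_*$, and $t\ge(1+\eta^2/2)^it_*$. If the node reached still waits, its defect is at most $e^{-10\eta^2t}$. By \eqref{eq:small} this forces
\[
9\eta^2t\le Ct_*+\log^+\frac1{\Delta_X(C2^k)}.
\]
This bounds $i$, and the total movement along the branch is at most
\[
C_\eta\sum_{k\ge k_0}\Big(2^{-k/20}+2^{-k}\log^+\log^+\frac1{\Delta_X(C2^k)}\Big).
\]
Since $\cB(X)<\infty$, this is less than $\beta/2$ when $k_0$ is large. The estimate applies to every initial segment of a branch. So all slit tori used remain $\beta$-balanced, and (iv) holds. This proves Theorem~\ref{thm:tree}.\qed

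\section{Initial step}

\begin{proposition}\label{prop:root}
If $X$ has genus two, is not a Veech surface, and has $\cB(X)<\infty$, then $X$ carries a $\zeta$-tree without leaves for every $\zeta$.
\end{proposition}

\begin{proof}
Cheung and Masur \cite[Section 4]{CM} proved that every non-Veech surface of genus two has an irrational slit torus. It is $2\beta$-balanced for some $\beta>0$, and it has flags of arbitrarily small cost. Given $k_0$, scale $X$ to area $2^{k_0}$ and apply Lemma~\ref{lem:exits} with $R\to\infty$. This gives flags with $2^{k_0}\epsilon(F)\in[c_0,1/c_0]$, with $|a|\to\infty$, and with $\sys X_F$ bounded below. Now apply Theorem~\ref{thm:tree}.
\end{proof}

\begin{proposition}\label{prop:strata}
Every connected component of a stratum of genus at least two contains a surface with an irrational slit torus.
\end{proposition}

\begin{proof}
By \cite[Lemma 20]{KZ}, the component contains the suspensions of a permutation $\pi$ of $\{1,\dots,m\}$ which interchanges $1$ and $m$ and is irreducible on $\{2,\dots,m-1\}$. Choose suspension vectors for this restriction whose sum $z$ is horizontal. The two broken lines they form lie strictly above and strictly below their chord.

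Give the letters $1$ and $m$ the vectors $w=(1,1)$ and $w'=(1,-\sqrt2)$. The resulting suspension polygon for $\pi$ contains the convex hexagon with sides $w,z,w',-w,-z,-w'$. The sides $\pm w$ and $\pm w'$ are glued in pairs. This gives a slit torus with slit $z$ and lattice $\langle w+z,w'+z\rangle$, which is irrational.
\end{proof}

\section{Cantor set and Hausdorff dimension 1/2}

The \emph{random descent} in a tree starts at the root and moves at each step to a uniformly chosen child. It stops if it reaches a leaf.

\begin{theorem}\label{thm:cantor}
Suppose that $X$, of any genus, carries a $\zeta$-tree in which the random descent is infinite with positive probability. Then $\dim_H\NE(X)\ge\frac12-3\zeta$.
\end{theorem}

\begin{proof}
By (i), $J(F)$ has length comparable to $\epsilon(F)/|a|^2$. So the intervals of an infinite branch shrink to a single direction, represented by a unit vector $\theta$.

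We first show that $\theta$ is nonergodic, by the argument of \cite[Theorem 2.1]{MS}. Replace the $T_j$ by their complements where necessary. By (iv) they converge in measure to a set $A$ with $0<|A|<1$. The flow for time $s$ in direction $\theta$ changes $T_j$ by a set of area at most $4|s|\,|z_j\times\theta|\le8|s|/|a_j|$. This tends to zero, so $A$ is invariant.

Let $m$ be the distribution of $\theta$ on the event that the descent is infinite. It is a nonzero measure, and (ii) and (iii) give $m(J(F))\le C|a|^{-(1-\zeta)}$. For small $r$, stop each branch at its first node with $|a|\ge r^{-1/2}$. The intervals of these nodes are disjoint, and by (i) and (iii) their lengths lie between $cr^{1+2\zeta}$ and $Cr$. An interval of length $r$ meets at most $Cr^{-2\zeta}$ of them. So its measure is at most $Cr^{(1-\zeta)/2-2\zeta}$, and the mass distribution principle completes the proof.
\end{proof}

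\section{Hausdorff dimension zero}\label{sec:zero}

\begin{theorem}\label{thm:zero}
If $X$ lies in any stratum and $\cB(X)=\infty$, then $\dim_H\NUE(X)=0$.
\end{theorem}

In a period chart, $\cB$ is lower semicontinuous and is infinite on the dense set of square-tiled surfaces. So dimension zero holds on a residual set in each stratum, as predicted in \cite{ChaM} on the basis of Boshernitzan's appendix to \cite{Che}. In particular, Theorem~\ref{thm:all} cannot be extended to all surfaces with dense orbit.

Let $g_t=\operatorname{diag}(e^t,e^{-t})$. Trevi\~no \cite[Theorem 3]{Tre} proved that the vertical flow of $X$ is uniquely ergodic if $\int_0^\infty\delta_t^2\,dt=\infty$, where $\delta_t$ is the length of a shortest essential closed curve on $g_tX$. Since $\delta_t\ge\sys(g_tX)$, we may use $\sys$ in its place.

In $\cH(2)$ we need more, because the height controls only pairs of intersection number zero. Recall that distinct cylinders of modulus greater than $1$ are disjoint. In $\cH(2)$, two disjoint cylinders either are parallel and fill the surface, or are the cylinders of a flag and of its dual. No three cylinders are pairwise disjoint.

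\begin{lemma}\label{lem:fat}
Suppose that the vertical flow of $X\in\cH(2)$ is not ergodic for area. Then there is $\alpha>0$ such that, for all large $t$, $g_tX$ has a cylinder of area at least $\alpha$ and modulus at least $10$.
\end{lemma}

\begin{proof}
Otherwise there are $t_n\to\infty$ such that the cylinders of modulus at least $10$ in $Y_n=g_{t_n}X$ have area tending to zero. Pass to a subsequence converging to a stable form. Area can be lost in such a limit only in cylinders whose moduli tend to infinity. So the limit consists of one or two closed translation surfaces of total area one. Their compact subsets away from finitely many points embed in $Y_n$ by almost isometric maps (see \cite[Section 2]{MiW}).

Suppose that there are two. They are tori, so $Y_n$ contains two disjoint pairs of cylinders, the cores in each pair meeting once. The central curve of each cylinder contains two regular Weierstrass points. Each pair therefore contains at least three. But a surface in $\cH(2)$ has only five. So the limit is connected.

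We conclude by Masur's argument \cite{Mas}. Let $A$ be invariant under the vertical flow. The horizontal flow of $Y_n$ for time at most $1$ is that of $X$ for time at most $e^{-t_n}$, so it changes $A$ by a set of area $o(1)$. Hence $1_A$ is asymptotically constant in measure on each embedded square. By connectedness the same holds on the whole surface. So $|A|\in\{0,1\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Call a direction \emph{Diophantine} if there are $c,\tau>0$ such that it makes an angle at least $c\|\gamma\|^{-\tau}$ with $\hol(\gamma)$ whenever $\gamma\in V$ and $\hol(\gamma)\ne0$. The other directions form a set of dimension zero. So it suffices to show that $\cB(X)<\infty$ if the vertical direction is Diophantine and not uniquely ergodic. Constants may now depend on $X$ and on this direction.

The vertical flow is minimal. Replace the transverse measure $|dx|$ by its average with the transverse measure of another invariant probability measure, and keep $dy$. This gives a surface $X'$ of area one in the same stratum, with the same vertical flow, for which area is not ergodic. For a saddle connection or core curve $\gamma$ of $X'$, let $|\gamma|_s$ be its length on $g_sX'$. Its horizontal period on $X$ is at most twice that on $X'$, and its vertical period is the same. Therefore
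\begin{equation}\label{eq:cross}
|\xi_X(\gamma,\gamma')|\le2|\gamma|_s|\gamma'|_s\quad\text{for all }s.
\end{equation}
Moreover, if $s$ is large and $|\gamma|_s\le C$, then
\begin{equation}\label{eq:short}
\|\gamma\|\le Ce^s,\qquad|\hol_X\gamma|\ge c\|\gamma\|,\qquad\angle(\hol_X\gamma,e_2)\le Ce^{-s}.
\end{equation}

\smallskip\noindent\textbf{Claim.} \emph{There is $\Lambda\ge2$ such that, if $t$ is large, $Q\le e^t$ and $\Delta_X(Q)\le e^{-\Lambda t}$, then $\sys(g_sX')^2\ge c/Q$ for some $s\in[t,\Lambda t]$.}

\smallskip
Choose $Y$ with $q(Y)\le Q$ and $\|\xi_X-\xi_Y\|\le2e^{-\Lambda t}$. Outside $\cH(2)$, the classes \emph{selected} at time $s$ are the shortest saddle connections of $g_sX'$. In $\cH(2)$ they are the cores of the cylinders of largest modulus among those of area at least $\alpha$, with $\alpha$ given by Lemma~\ref{lem:fat} for $X'$. Selected classes satisfy \eqref{eq:short}. Those selected at times up to $\Lambda t$ have nonzero holonomy on $Y$, since $\xi_Y$ is close to $\xi_X$.

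Suppose that all classes selected during $[t,(\tau+1)t]$ are parallel on $Y$. Then the first and the last make an angle at most $Ce^{-\Lambda t}$ on $X$. So the first is within $Ce^{-(\tau+1)t}$ of the vertical, contrary to the Diophantine condition.

Hence at some time $s_0$ in this interval two classes $\gamma,\gamma'$ with $\xi_Y(\gamma,\gamma')\ne0$ are both selected. In $\cH(2)$ their cylinders are disjoint. In every case, then, $|\xi_Y(\gamma,\gamma')|\ge1/Q$. If $\Lambda$ is large, \eqref{eq:short} and \eqref{eq:cross} give
\begin{equation}\label{eq:product}
|\gamma|_s|\gamma'|_s\ge1/(4Q)\quad\text{for all }s.
\end{equation}
Outside $\cH(2)$ this proves the claim with $s=s_0$.

In $\cH(2)$, let $a,b$ be the holonomies of $\gamma,\gamma'$ on $X'$. Let $s\ge s_0$ be the first time at which both $|g_s(a\pm b)|\ge|g_sa|/10$. Before that time $|\gamma'|/|\gamma|$ stays in $[0.9,1.1]$. The two moduli are equal at $s_0$, so they stay within a factor $3/2$ of each other. The larger modulus cannot drop below $10$, since Lemma~\ref{lem:fat} would then give three disjoint cylinders. Thus $\gamma$ stays of bounded length. By \eqref{eq:short} and the Diophantine condition, $s\le\tau\log\|\gamma\|+C\le\Lambda t$.

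At time $s$ both moduli are at least $6$, and $|\gamma|_s$ and $|\gamma'|_s$ are comparable. Every saddle connection either crosses one of the two cylinders or has holonomy $\pm a$, $\pm b$ or $\pm a\pm b$ on $X'$. So $\sys(g_sX')\ge c|\gamma|_s$, and \eqref{eq:product} proves the claim.

\smallskip
Let $k(i)$ be the least $k\ge1$ with $\Delta_X(2^k)\le\exp(-\Lambda^{i+1})$, or $\infty$ if there is none. If $i$ is large and $k(i)\le i$, the claim with $t=\Lambda^i$ shows that $[\Lambda^i,\Lambda^{i+1}]$ contributes at least $c2^{-k(i)}$ to $\int\sys(g_sX')^2ds$. This integral is finite by Trevi\~no's theorem. Hence
\[
\sum_k2^{-k}\,\#\{i:k(i)\le k\}=2\sum_i2^{-k(i)}<\infty.
\]
Since $\#\{i:k(i)\le k\}\ge\log^+\log^+(1/\Delta_X(2^k))/\log\Lambda-2$, we get $\cB(X)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If $X$ is not a Veech surface and $\cB(X)<\infty$, then Proposition~\ref{prop:root} and Theorem~\ref{thm:cantor} give $\dim_H\NE(X)\ge1/2$. Masur's theorem gives $\dim_H\NUE(X)\le1/2$. In the remaining cases the dimension is zero, by the Veech dichotomy \cite{Vee} or by Theorem~\ref{thm:zero}.
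\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $q(Y)\le Q$. In $\cH(1,1)$ the values of $\xi_Y$ are rational with denominator at most $Q$. In $\cH(2)$ they have the form $\frac12\gamma\cdot\gamma'+n/(2\sqrt D)$ with $n\in\Z$ and $D\le Q^2$. Also $\xi_Y\ne\xi_X$, because $X$ is not a Veech surface. In either case of the corollary it follows that $\Delta_X(Q)\ge cQ^{-C}$, using Liouville's inequality for algebraic periods. So $\cB(X)<\infty$.
\end{proof}

\section{Almost every surface in higher genus}

We now prove Theorem~\ref{thm:all}. Let $\mu$ be the ergodic affine probability measure on the area-one locus of $\mathcal M$. We may pass to a finite cover on which there are no orbifold points.

Slit tori persist under small deformations. In a chart of $\mathcal M$, the direction of the slit relative to the lattice is an analytic function, so it is either constant or almost never rational. The hypothesis therefore gives $\beta>0$ such that a set of surfaces of positive measure has a $2\beta$-balanced irrational slit torus. From here on, all flags are required to have irrational slit torus.

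\subsection{The measure on flags}
Counting flags over $\mu$ defines an invariant measure on the space of pairs $(X,F)$. The group $\SL_2(\R)$ acts freely on this space. So the measure is the product of Haar measure and a measure $\nu$ on the quotient $\cF$. Since $\SL_2(\R)$ is unimodular, every invariant Borel function $f(F,F')\ge0$ of two flags of one surface satisfies
\begin{equation}\label{eq:transport}
\int\sum_{F'}f(F,F')\,d\nu(F)=\int\sum_Ff(F,F')\,d\nu(F').
\end{equation}
Let $\cF_k\subset\cF$ be the set where $2^k\epsilon(F)\in[c_0,1/c_0]$, with $k$ large.

\begin{lemma}\label{lem:Kac}
We have $\nu(\cF_k)\le C$. There is a measure-preserving bijection $S$ of $\cF_k$, defined almost everywhere, such that $S(F)=(T_1,a,z_1)\ne F$ is a flag of the same surface with the same cylinder. Moreover, $|z_1|\le K$ on $X_F$ outside a set of measure $C/K$. Here $C$ may depend on $\mu$.
\end{lemma}

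\begin{proof}
Count oriented cylinders over $\mu$, and disintegrate over the core vector $a\in\R^2\setminus\{0\}$ with respect to Lebesgue measure. The fibre $a=e_1$ carries a measure invariant under the horocycle flow fixing $e_1$. This measure is finite, because the number of saddle connections of length at most $1$ is $\mu$-integrable \cite{EM}.

The flags of $\cF_k$, placed with $z$ vertical, form a cross-section to this flow with transverse measure $\nu$. Let $S$ be the first return map. If $z_1=(x,y)$ on $X_F$, then $y\le c_0^{-2}$, and the return time is $|x|/(y\,\epsilon(F))$. By \eqref{eq:forward} this is at least $\max(1,c|z_1|)$. The lemma now follows from Poincar\'e recurrence and Kac's formula.
\end{proof}

On $X_F$ the lattice of $T$ is generated by $e_1$ and a vector $(\theta,|T|/\epsilon(F))$, where $\theta=\theta(F)\in\R/\Z$ and $|T|$ is the area on $X$.

\begin{lemma}\label{lem:Dani}
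Under $\nu$, the parameter $\theta$ is uniformly distributed conditionally on $|T|$ and $\epsilon(F)$.
\end{lemma}

\begin{proof}
In the same way, irrational slit tori with $z=e_2$ carry a finite measure invariant under $u_s$. The flags, placed with $a$ horizontal, form a cross-section with transverse measure $\nu$. Condition on the invariant function $|T|$. The distribution of the lattice is then $u_s$-invariant and gives no mass to periodic orbits, because the slit is irrational. By Dani's classification \cite{Dan} it is Haar measure. The transverse measure of Haar measure on lattices with a primitive vector $(x,0)$ is a multiple of $x\,dx\,d\theta$; compare \cite{ACh}.
\end{proof}

\subsection{Survival}
\begin{proof}[Proof of Theorem~\ref{thm:all}]
Fix $\zeta$, and choose $k_0$ so large that $\sum_{k\ge k_0}2^{1-k}/c_0<\beta/4$. The set $\mathcal R$ of $2\beta$-balanced flags in $\cF_{k_0}$ has positive measure. Put $K_k=K_*e^{k^2}$ and $R_k=K_k^m$, where $m$ is large in terms of $\zeta$ and $K_*$ is chosen below.

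Call $F\in\cF_k$ \emph{good} if $F_1=S(F)$ has $|z_1|\le K_k$ on $X_F$, and $n\theta(F_1)$ is at distance at least $1/K_k$ from $\Z$ for $1\le n\le4/c_0$. By Lemmas~\ref{lem:Kac} and \ref{lem:Dani}, the other flags of $\cF_k$ have measure at most $C/K_k$. They will be leaves.

Let $F$ be a good node. By Dirichlet's theorem, $T_1$ has a flag whose cost on $X$ lies between $c_02^{-k}/K_k$ and $2^{-k-1}$, and whose core has length at most $C2^k$ on $X_{F_1}$. Scale $X_{F_1}$ to area $2^{k+1}$. The children of $F$ are the flags of $(T_1,z_1)$ in $\cF_{k+1}$ whose slope on this surface lies in $[R_k,2R_k]$.

Start from a root in $\mathcal R$. By \eqref{eq:forward} and the choice of $k_0$, all slit tori that occur are $\beta$-balanced and (iv) holds. By Lemma~\ref{lem:exits}, a good node has at least $c2^{-k}R_k$ children. By \eqref{eq:slopes} and the injectivity of $S$, a flag is a child of at most $C2^{-k}R_k$ balanced flags.

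Choose the root according to the normalized restriction of $\nu$ to $\mathcal R$, and run the random descent. By \eqref{eq:transport} and the two bounds just obtained, the distribution of the node in $\cF_k$ has density at most $C^{k-k_0}/\nu(\mathcal R)$. The probability of ever reaching a leaf is therefore at most
\[
\frac1{\nu(\mathcal R)}\sum_{k\ge k_0}\frac{C^{k-k_0+1}}{K_*e^{k^2}},
\]
which is less than $1$ for large $K_*$. So for a set of roots of positive measure, the descent is infinite with positive probability.

Represent such a root on a surface where $a\perp z$ and $|a|$ is very large. By \eqref{eq:forward}, Lemma~\ref{lem:children} applies at each good node with $\Lambda=CK_k$ and $R=R_k$. Along a branch $\log|a|$ grows like $k^3$, whereas $\log R_k$ grows like $k^2$. So (i)--(iii) hold when $m$ and the initial $|a|$ are large. Theorem~\ref{thm:cantor} gives $\dim_H\NE\ge\frac12-3\zeta$ on this surface, and hence on its whole $\SL_2(\R)$-orbit.

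These orbits form an invariant set of positive $\mu$-measure, which has full measure by ergodicity. Letting $\zeta\to0$ and applying Masur's upper bound proves the first assertion. The assertion about strata follows from Proposition~\ref{prop:strata}.
\end{proof}

\end{document}
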